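\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\vre}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title{Dense trajectories and Dirichlet's theorem on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

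\begin{abstract}
We prove that, for any choice of weights, Dirichlet's theorem cannot be improved at almost any point of an irrational affine hyperplane in $\R^n$. More generally, almost every point of a $C^{1,1}$ hypersurface either lies on a rational hyperplane or has a dense trajectory in $\SL_{n+1}(\R)/\SL_{n+1}(\Z)$. No curvature condition and no Diophantine condition is imposed. For equal weights the same holds for $C^{1,\alpha}$ hypersurfaces, for every $\alpha>0$. We also construct a $C^1$ hypersurface on which the totally irrational singular vectors have positive measure.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

Let $n\ge2$, and let $\br=(r_1,\dots,r_n)$ be a vector of \emph{weights}, that is, of positive numbers with sum $1$. By the weighted form of Dirichlet's theorem, for all $\bv\in\R^n$ and $Q>1$ the system
\begin{equation}\label{eq: dirichlet}
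|qv_i-p_i|<\sigma Q^{-r_i}\quad(i=1,\dots,n),\qquad 1\le q\le\sigma Q
\end{equation}
has an integer solution when $\sigma=1$. One says that $\bv$ \emph{admits an improvement in Dirichlet's theorem w.r.t.\ $\br$} if, for some $\sigma<1$, the system is solvable for all large $Q$. If this holds for every $\sigma>0$, then $\bv$ is \emph{singular}. Every point of a rational affine hyperplane is singular. A point lying on no such hyperplane is called \emph{totally irrational}. Lebesgue almost every vector admits no improvement \cite{DS,KW}, and one would like to know which submanifolds inherit this property.

Shi and Weiss \cite{SW} showed that it is inherited by a planar line which contains a vector that is badly approximable w.r.t.\ $\br$. For equal weights, Kleinbock, de Saxc\'e, Shah and Yang \cite{KSSY} extended this to all irrational planar lines. Shah and Yang \cite{SY1,SY3} treated affine subspaces of $\R^n$, again for equal weights, under Diophantine and arithmetic conditions on the subspace. For unequal weights, see also the equidistribution theorem of Chow and Yang \cite{CY} for Diophantine planar lines. Our first result settles the case of codimension one, in all dimensions and for all weights.

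\begin{thm}\label{thm: hyperplane}
Let $\mathcal L\subset\R^n$ be an affine hyperplane and let $\br$ be any weights. Almost every point of $\mathcal L$ admits no improvement in Dirichlet's theorem w.r.t.\ $\br$ if and only if $\mathcal L$ is not rational.
\end{thm}

The problem has also been studied for curved submanifolds. Shah \cite{S09,S10} solved it for analytic curves lying in no hyperplane, Shi and Weiss \cite{SW} for nondegenerate $C^2$ planar curves, and Shah and Yang \cite{SY2} for nondegenerate $C^{2n}$ curves in $\R^n$; see also \cite{SoW}. All of these results assume nondegeneracy or analyticity. They do not apply, for instance, to a $C^\infty$ planar curve whose curvature vanishes on a Cantor set of positive length. For hypersurfaces we show that neither assumption is needed. By a \emph{$C^{1,\alpha}$ hypersurface} we mean a set which is locally the graph of a function with $\alpha$-H\"older gradient, and we equip it with surface measure.

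\begin{thm}\label{thm: hypersurface}
Let $\mathcal M\subset\R^n$ be a $C^{1,\alpha}$ hypersurface, $0<\alpha\le1$, and suppose that
\begin{equation}\label{eq: hypothesis}
\alpha=1\qquad\text{or}\qquad\max_i r_i<(1+\alpha)\min_i r_i.
\end{equation}
Then almost every point of $\mathcal M$ either lies on a rational hyperplane or admits no improvement in Dirichlet's theorem w.r.t.\ $\br$.
\end{thm}

Thus the theorem applies to every $C^2$ hypersurface with any weights, and to every $C^{1,\alpha}$ hypersurface with equal weights. It contains Theorem \ref{thm: hyperplane}. It also contains Theorems 1.1, 1.2 and 1.6 of \cite{SW}, since a nondegenerate planar curve meets each line in a null set.

These statements come from dynamics on the space $X=\SL_{n+1}(\R)/\SL_{n+1}(\Z)$ of unimodular lattices in $\R^{n+1}$. Put
\[
f_t^{(\br)}=\diag(e^{r_1t},\dots,e^{r_nt},e^{-t}),\qquad
\bar u(\bv)=\begin{pmatrix}I_n&\bv\\0&1\end{pmatrix}\Z^{n+1},
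\]
and call $\{f_t^{(\br)}\bar u(\bv):t\ge0\}$ the \emph{trajectory} of $\bv$. Theorem \ref{thm: hypersurface} is a consequence of:

\begin{thm}\label{thm: dense}
Under the hypotheses of Theorem \ref{thm: hypersurface}, almost every point of $\mathcal M$ either lies on a rational hyperplane or has a dense trajectory in $X$.
\end{thm}

Density cannot be replaced here by equidistribution, which already fails for some irrational planar lines \cite{KSSY}. Nor does the dichotomy extend to codimension two: \cite[Theorem 5.1]{SW} gives a segment in $\R^3$, lying in no rational plane, all of whose points admit an improvement. Our last result concerns the regularity assumption.

\begin{thm}\label{thm: examples}
Let $n\ge2$.
\begin{enumerate}
\item For equal weights, there is a $C^1$ hypersurface in $\R^n$ on which the totally irrational singular vectors have positive measure.
\item For each $\alpha\in(0,1)$ there are weights $\br$ and a $C^{1,\alpha}$ hypersurface in $\R^n$ on which the totally irrational vectors with nondense trajectory have positive measure.
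\end{enumerate}
\end{thm}

So, on the H\"older scale, Theorem \ref{thm: dense} is optimal both as a statement about equal weights and as a statement about all weights at once. We do not determine the critical exponent for an individual vector of unequal weights.

The proof has two ingredients. In \S\ref{sec: unipotent} we use Ratner's theorem to show that the only obstruction to density is a rational subspace whose covolume stays bounded along a long unipotent orbit. In \S\ref{sec: nondivergence} we study the covolume of a rational subspace as a function on $\mathcal M$. The main observation is that in dimension at least two these functions are good in the sense of Kleinbock and Margulis \cite{KM}, although for lines they need not be. Applying the method of \cite{KM} with the lines left out, we find that the obstruction can be taken to be a single integer vector. In \S\ref{sec: density} we show that this vector cannot be replaced by another as time passes, so that it defines a rational hyperplane through the point. The reduction to integer vectors follows the pattern of \cite{KSSY,SY1}. Working on shrinking pieces of a manifold, and straightening the tangent space by a linear map, are ideas from \cite{S09,SY2}. The examples are in \S\ref{sec: examples}.

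\section{Long orbits of a unipotent group}\label{sec: unipotent}

Let $V=\R^{n+1}$, with basis $e_0,\dots,e_n$. We use the sup-norm on $V$ and on its exterior powers, and $|\cdot|$ for Lebesgue measure. \emph{The index $j$ always runs over $1,\dots,n-1$.} For $\Lambda\in X$, a subspace $W\subset V$ is \emph{$\Lambda$-rational} if it is spanned by $W\cap\Lambda$. It is then \emph{represented} by the wedge product of a basis of $W\cap\Lambda$, which is unique up to sign. We call $W$ \emph{proper} if $W\ne0,V$.

For $1\le i\le n$ let $E_i$ be the matrix which sends $e_i$ to $e_0$ and kills the other basis vectors. We let it act on $\bigwedge V$ as a derivation. The product of any two of these operators is zero. Hence, for $\xi\in\R^n$, the matrix $h(\xi)=\exp\sum\xi_iE_i$ acts on $\bigwedge V$ as $1+\sum\xi_iE_i$. For $\xi\in\R^{n-1}$ we write $h(\xi)=h(\xi,0)$, and we set $U=h(\R^{n-1})$. For a box $B=\prod_j[-T_j,T_j]$ put
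\[
\|\omega\|_B=\|\omega\|+\max_jT_j\|E_j\omega\|\asymp\sup_{\xi\in B}\|h(\xi)\omega\|.
\]

Following \cite{KM}, a continuous function $\psi\ge0$ is \emph{$(C,1)$-good} on an open set if, for every ball $B$ in that set and every $\vre>0$,
\[
|\{s\in B:\psi(s)<\vre\}|\le C\,\frac{\vre}{\sup_B\psi}\,|B|.
\]
The norm of an affine map satisfies this inequality, on balls and on boxes, with $C$ depending only on the dimension of the domain.

This section is devoted to the following statement.

\begin{prop}\label{prop: boxes}
Let $\Lambda_i\in X$, and let $B_i$ be boxes as above, all of whose sides tend to infinity. Suppose that $\inf\|\omega\|_{B_i}\to\infty$, where the infimum is over the elements representing proper $\Lambda_i$-rational subspaces. Then for every nonempty open $O\subset X$,
\[
\liminf_{i\to\infty}\frac{|\{\xi\in B_i:h(\xi)\Lambda_i\in O\}|}{|B_i|}>0.
\]
\end{prop}

\begin{lem}\label{lem: ratner}
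If no proper $\Lambda$-rational subspace is $U$-invariant, then $\overline{U\Lambda}=X$.
\end{lem}

\begin{proof}
Give $V$ the rational structure defined by $\Lambda$, and let $\mathbf H$ be the smallest algebraic $\Q$-subgroup of $\SL(V)$ containing $U$. By Ratner's theorem \cite{Ra} and \cite[Proposition 3.2]{S91}, $\overline{U\Lambda}=\mathbf H(\R)^\circ\Lambda$ and the radical of $\mathbf H$ is unipotent. The fixed space of the radical is nonzero, rational and $U$-invariant, so it equals $V$. Hence the Lie algebra $\mathfrak h$ of $\mathbf H(\R)$ is semisimple. By \cite{Mo} it is closed under adjoints for some inner product on $V$. The maps $E_j$ and their adjoints generate $\mathfrak{sl}(V')$, where $V=V'\oplus V''$ is an orthogonal decomposition with $\dim V'=n$.

If $\mathfrak h$ preserved one of $V',V''$, it would preserve both, and by semisimplicity it would kill the line $V''$. This line would be the fixed space of $\mathbf H$, hence rational, which is excluded. So $\mathfrak h$ preserves neither. If $n=2$, it follows that $\mathfrak h=\mathfrak{sl}(V)$, because a nonzero semisimple subalgebra of $\mathfrak{sl}_3$ has dimension $3$ or $8$. If $n\ge3$, then
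\[
\mathfrak{sl}(V)=\mathfrak{sl}(V')\oplus\Hom(V',V'')\oplus\Hom(V'',V')\oplus\R
\]
is a sum of pairwise non-isomorphic irreducible $\mathfrak{sl}(V')$-modules. Therefore $\mathfrak h$ contains the two middle summands, and these generate $\mathfrak{sl}(V)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: boxes}]
Let $\mu$ be a weak-$*$ limit point of the images of normalized Lebesgue measure on $B_i$ under $\xi\mapsto h(\xi)\Lambda_i$, and pass to the corresponding subsequence. It suffices to show that $\mu$ has full support. The measure $\mu$ is $U$-invariant. By \cite[Theorem 5.2]{KM}, the proportion of $\xi\in B_i$ for which $h(\xi)\Lambda_i$ has a nonzero vector shorter than $\vre$ is $O(\vre)$, so $\mu(X)=1$.

For $1\le k\le n$, say that a subspace has \emph{type $k$} if it is $k$-dimensional and contains $e_0$. Say that it has \emph{type $n+1$} if it is a line in $P=\R e_0+\R e_n$. A $U$-invariant subspace either contains $e_0$ or lies in $P$, so every proper $U$-invariant subspace has a type. Let $Z_k$ be the set of lattices having a rational subspace of type at most $k$, and let $Z_0=\varnothing$. We will show that $\mu(Z_{n+1})=0$. By Lemma \ref{lem: ratner}, the support of $\mu$ then contains a dense $U$-orbit, and we are done. The argument is a simple case of the linearization method of \cite{DM}.

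A lattice outside $Z_{k-1}$ has at most one rational subspace of type $k$. Indeed, two of them would produce one of smaller type: their intersection if $k\le n$, and their sum $P$ if $k=n+1$. A subspace of the right dimension, represented by $\omega$, has type $k$ exactly when $\Delta(\omega)=0$. Here $\Delta(\omega)=\|e_0\wedge\omega\|$ if $k\le n$, and $\Delta(\omega)=\max_j\|E_j\omega\|$ if $k=n+1$. The function $\Delta$ is $U$-invariant.

Suppose that $\mu(Z_k\sm Z_{k-1})>0$. Choose $R$ and a compact set $K\subset Z_k\sm Z_{k-1}$ of positive measure, such that the type $k$ subspace of each lattice in $K$ has $\|\omega\|<R$. Let $R'>R$. By compactness and uniqueness, there are $\eta>0$ and an open set $\Omega\supset K$ with the following property. Each lattice in $\Omega$ has exactly one rational subspace of the right dimension with $\|\omega\|\le R'$ and $\Delta(\omega)<\eta$, and this subspace has $\|\omega\|<R$.

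Let $A_i=\{\xi\in B_i:h(\xi)\Lambda_i\in\Omega\}$. For $\xi\in A_i$, let $h(\xi)\omega_\xi$ represent this subspace of $h(\xi)\Lambda_i$. Let $B_\xi=\xi+\lambda B_i$ be the largest box of this form on which $\|h(\cdot)\omega_\xi\|\le R'$. For large $i$, the hypothesis forces $\lambda<2$ for all $\xi \in A_i$. If $\xi'\in A_i\cap B_\xi$, then $\omega_{\xi'}=\pm\omega_\xi$ by uniqueness, and so $\|h(\xi')\omega_\xi\|<R$. Since $h(\cdot)\omega_\xi$ is affine and its norm has supremum $R'$ on $B_\xi$, we get $|A_i\cap B_\xi|\ll(R/R')|B_\xi|$. By the Besicovitch covering theorem, $|A_i|\ll(R/R')|3B_i|$. Hence $\mu(K)\le\mu(\Omega)\ll R/R'$, with a constant depending only on $n$. Letting $R'\to\infty$ gives a contradiction.
\end{proof}

\section{Nondivergence along a hypersurface}\label{sec: nondivergence}

In this section we prove the measure estimate which replaces nondegeneracy. Fix a function $g:\R^{n-1}\to\R$ whose gradient is bounded and $\alpha$-H\"older, and fix a ball $B_0\subset\R^{n-1}$. Implied constants may depend on these data. Subspaces are rational with respect to $\Z^{n+1}$.

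Let $\varphi(s)=(s,g(s))$, and for $v=(p,\bq)\in V$ let $F_v(s)=p+\bq\cdot\varphi(s)$. For $D\in\R^{n-1}$, let $z(D)$ be the linear map $(x_0,x,x_n)\mapsto(x_0,x+x_nD,x_n)$. Put $A(s)=z(\nabla g(s))h(\varphi(s))$, so that
\[
A(s)v=\big(F_v(s),\nabla F_v(s),q_n\big).
\]
For $\bt\in\R^n_{\ge0}$ set $t_0=t_1+\dots+t_n$, $t_*=\min_{1\le i\le n}t_i$, and
\[
a_\bt=\diag(e^{t_0},e^{-t_1},\dots,e^{-t_n}),\qquad\ell_\bt=e^{-(t_n-t_*)/\alpha}.
\]
Then
\begin{equation}\label{eq: conj}
a_\bt E_ia_\bt^{-1}=e^{t_0+t_i}E_i,\qquad a_\bt z(D)a_\bt^{-1}=z\big((e^{t_n-t_j}D_j)_j\big).
\end{equation}
For $\rho\ge0$ and a subspace $W$ represented by $w$, define
\[
\Psi_{\bt,\rho}(s,W)=\|a_\bt A(s)w\|+\rho\max_j\|a_\bt E_jA(s)w\|.
\]
This equals $1$ for $W=0$ and for $W=V$. For a line with primitive vector $v$,
\begin{equation}\label{eq: line}
\Psi_{\bt,\rho}(s,\R v)=\|a_\bt A(s)v\|+\rho e^{t_0}\|\nabla F_v(s)\|.
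\end{equation}
For fixed $\bt,\rho,s$ we have, uniformly,
\begin{equation}\label{eq: submodular}
\Psi(W\cap W')\,\Psi(W+W')\ll\Psi(W)\,\Psi(W').
\end{equation}
Indeed, covolumes in any lattice satisfy this inequality \cite[Lemma 5.6]{EMM}. Apply it to $a_\bt h(\zeta)A(s)\Z^{n+1}$ with $\|\zeta\|\le\rho$. Each covolume is $\ll\Psi$ for all such $\zeta$, and is $\gg\Psi$ for more than half of them.

Let $\mathcal S$ be the set of subspaces $W$ with $2\le\dim W\le n$. If $\omega\in\bigwedge^kV$ and $k\ge2$, then every basis $k$-vector not involving $e_0$ involves some $e_j$. Therefore
\begin{equation}\label{eq: key}
\|E_n\omega\|\le\max_j\|E_j\omega\|=\|\text{the part of $\omega$ not involving $e_0$}\|.
\end{equation}
This fails for $k=1$, which is the reason for leaving out the lines.

\begin{lem}\label{lem: good}
There are $c,C>0$ such that, for all $\bt$, $\rho$ and $W\in\mathcal S$, the function $\Psi_{\bt,\rho}(\cdot,W)$ is $(C,1)$-good on every ball $\tilde B$ of radius $c\ell_\bt$. Moreover, if $B\subset\tilde B$ is a ball of radius $\delta$ and $s\in B$, then $\sup_B\Psi_{\bt,\rho}(\cdot,W)\gg\Psi_{\bt,\delta}(s,W)$.
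\end{lem}

\begin{proof}
Let $s_0$ be the center of $\tilde B$. Put $R(s)=g(s)-g(s_0)-\nabla g(s_0)\cdot(s-s_0)$ and $D=\nabla R$. A direct computation gives
\[
A(s)=z(D(s))\,h(s-s_0,R(s))\,A(s_0).
\]
For small $c$ we have $\|D\|\le\frac12e^{t_*-t_n}$ on $\tilde B$. By \eqref{eq: conj}, the matrix $z_s=a_\bt z(D(s))a_\bt^{-1}$ and its inverse are then bounded. Let $w_0=A(s_0)w$, $M=\max_j\|a_\bt E_jw_0\|$, and
\[
\Phi(s)=a_\bt w_0+\sum_j(s-s_0)_j\,a_\bt E_jw_0+R(s)\,a_\bt E_nw_0.
\]
Applying \eqref{eq: key} to $a_\bt w_0$ and using \eqref{eq: conj}, we get $\|a_\bt E_nw_0\|\le e^{t_n-t_*}M$. Hence
\begin{equation}\label{eq: derivative}
\|\partial_j\Phi-a_\bt E_jw_0\|\le M/2\quad\text{on }\tilde B.
\end{equation}
Since $z(D)^{-1}E_jz(D)=E_j+D_jE_n$, we have $a_\bt A(s)w=z_s\Phi(s)$ and $a_\bt E_jA(s)w=z_s\partial_j\Phi(s)$. Thus, uniformly in $\rho\ge0$,
\[
\Psi_{\bt,\rho}(s,W)\asymp\|\Phi(s)\|+\rho M\quad\text{on }\tilde B.
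\]

If $M=0$ then $\Phi$ is constant and there is nothing to prove, so assume $M>0$. By \eqref{eq: derivative}, $\Phi$ varies by $O(\delta M)$ on $B$. Also some coordinate of $\Phi$ is monotone in some coordinate direction, with slope at least $M/2$. Consequently $\sup_B\|\Phi\|\gg\|\Phi(s)\|+\delta M$, which is the second assertion, and
\[
|\{s\in B:\|\Phi(s)\|<\vre\}|\ll\frac{\vre}{\delta M}|B|.
\]
If $\sup_B\|\Phi\|+\rho M\ll\delta M$, this is the inequality required of a good function. Otherwise $\|\Phi\|+\rho M$ is constant on $B$ up to a factor of $2$, and that inequality is trivial.
\end{proof}

We will use the following case of \cite[Theorem 4.1]{KM}.

\begin{thm}[Kleinbock--Margulis]\label{thm: KM}
Let $\mathcal S$ be a partially ordered set whose chains have at most $n$ elements. Let $B\subset\R^{n-1}$ be a ball, and let $\psi_W$, $W\in\mathcal S$, be $(C,1)$-good functions on $3^nB$ with $\sup_B\psi_W\ge c_1>0$. Suppose that at each point only finitely many $\psi_W$ are less than $c_1$. Let $0<\vre\le c_1$. Then for all $s\in B$ outside a set of measure $O_{n,C}(\vre/c_1)|B|$, there is a chain $\Sigma\subset\mathcal S$, possibly empty, such that $\psi_W(s)\le c_1$ for $W\in\Sigma$, and $\psi_W(s)\ge\vre$ for every $W\in\mathcal S$ comparable with all elements of $\Sigma$.
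\end{thm}

Put
\[
\Theta_\bt(s)=\inf_{W\in\mathcal S}\Psi_{\bt,\ell_\bt}(s,W).
\]

\begin{prop}\label{prop: one line}
Let $\vre>0$ be small. For all $\bt$ and $\rho$ there is a set of measure $O(\vre)$ such that every $s\in B_0$ outside it with $\Theta_\bt(s)\ge1$ has the following properties, where $\Psi=\Psi_{\bt,\rho}(s,\cdot)$.
\begin{enumerate}
\item Every subspace $W$ with $\Psi(W)\le\vre^{n+1}$ contains a line $L$ with $\Psi(L)\le\vre$.
\item At most one line $L$ has $\Psi(L)\le\vre^{n+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Cover $B_0$ by balls of radius $3^{-n}c\ell_\bt$ and of total measure $O(1)$. Keep only the balls containing a point where $\Theta_\bt\ge1$. By Lemma \ref{lem: good}, on each of these Theorem \ref{thm: KM} applies to the functions $\Psi_{\bt,\rho}(\cdot,W)$, $W\in\mathcal S$, with a fixed $c_1\le1$. Outside a set of measure $O(\vre)$ we obtain a chain $W_1\subset\dots\subset W_l$, $l\le n-1$. Put $W_{l+1}=V$. Then $\Psi(W_i)\le1$ for all $i$. Moreover,
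\begin{equation}\label{eq: marked}
\text{a subspace comparable with all the $W_i$ and having $\Psi<\vre$ is a line.}
\end{equation}

Let $\Psi(W)\le\vre^{n+1}$. For $i\le l$, the subspace $(W\cap W_{i+1})+W_i$ lies between $W_i$ and $W_{i+1}$, so it has $\Psi\ge\vre$. Applying \eqref{eq: submodular} to $W\cap W_{i+1}$ and $W_i$ gives $\Psi(W\cap W_i)\ll\vre^{-1}\Psi(W\cap W_{i+1})$. Hence $\Psi(W\cap W_1)\ll\vre^2$, and $W\cap W_1$ is a line by \eqref{eq: marked}. This proves (i). It also shows that every line with $\Psi\le\vre^{n+1}$ lies in $W_1$. Two such lines would span a plane in $W_1$ with $\Psi\ll\vre^{2n+2}$, contrary to \eqref{eq: marked}.
\end{proof}

\begin{cor}\label{cor: ae}
For almost every $s\in B_0$ and every $\eta>0$, the following hold whenever $t_0$ is large enough and $\Theta_\bt(s)\ge t_0$.
\begin{enumerate}
\item If $e^{-2t_0}\le\rho\le1$ and $\Psi_{\bt,\rho}(s,W)\le e^{-\eta t_0}$ for some $W$, then $\Psi_{\bt,\rho}(s,L)\le1$ for some line $L$.
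\item Any two $v\in\Z^{n+1}$ with $\|a_\bt A(s)v\|\le e^{-\eta t_0}$ are proportional.
\end{enumerate}
\end{cor}

\begin{proof}
We may take $\eta$ rational. Apply Proposition \ref{prop: one line} with $\vre=e^{-\eta t_0/(n+2)}$, for all integer vectors $\bt$ and all $\rho\in\{0\}\cup\{e^{-k}:k\in\Z,\ 0\le k\le3t_0\}$. The measures of the exceptional sets have a finite sum, so the Borel--Cantelli lemma applies. Rounding $\bt$ and $\log\rho$ to integers changes $\Psi$ and $\Theta$ by bounded factors only.
\end{proof}

The condition on $\Theta_\bt$ will be checked by comparison with an earlier time.

\begin{lem}\label{lem: expansion}
Let $0\le b_i\le t_i$ for $i=1,\dots,n$, and let $b_0=\sum b_i$. Let $\lambda$ be the length of a shortest nonzero vector of $a_\bb A(s)\Z^{n+1}$. Then
\[
\Theta_\bt(s)\gg e^{\min_i(t_i-b_i)}\min(1,\ell_\bt e^{b_0})\,\lambda^n,
\]
the minimum in the exponent being over $1\le i\le n$.
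\end{lem}

\begin{proof}
Let $w$ represent $W\in\mathcal S$ and put $\omega=a_\bb A(s)w$. By Minkowski's theorem, $\lambda\le1$ and $\|\omega\|\gg\lambda^n$. The matrix $a_{\bt-\bb}$ multiplies a basis vector $e_0\wedge e_I$, with $I\subsetneq\{1,\dots,n\}$, by $\exp\sum_{i\notin I}(t_i-b_i)\ge e^{\min_i(t_i-b_i)}$. If a largest coordinate of $\omega$ involves $e_0$, the first term of $\Psi_{\bt,\ell_\bt}$ gives the bound. Otherwise $\|E_j\omega\|=\|\omega\|$ for some $j$, by \eqref{eq: key}. All coordinates of $E_j\omega$ involve $e_0$, and $a_\bt E_jA(s)w=e^{b_0+b_j}a_{\bt-\bb}E_j\omega$. So the second term gives the bound.
\end{proof}

\section{Density of trajectories}\label{sec: density}

We now prove Theorems \ref{thm: dense}, \ref{thm: hypersurface} and \ref{thm: hyperplane}. Passing to the dual lattice, followed by a fixed signed permutation of coordinates, is a homeomorphism of $X$ which takes $f_t^{(\br)}\bar u(\bv)$ to $a_{t\br}h(\bv)\Z^{n+1}$. From now on we use this form of the trajectory.

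At a point of $\mathcal M$, choose a coordinate of least weight among those in which the normal vector is nonzero. After permuting coordinates and weights, we may assume it is the last one. Near the point, $\mathcal M$ is then the graph of a function $g$ as in \S\ref{sec: nondivergence}. It therefore suffices to consider the points $\varphi(s)$ with $s$ in
\[
S=\{s\in B_0:\partial_jg(s)=0\text{ for all }j\in J\},\qquad\text{where }J=\{j:r_j<r_n\}.
\]
Let $r_*=\min_ir_i$. By \eqref{eq: hypothesis}, we are in one of two cases:
\begin{itemize}
\item[] \emph{Case I:} $r_n<(1+\alpha)r_*$.
\item[] \emph{Case II:} $r_n\ge(1+\alpha)r_*$, $\alpha=1$ and $J\neq\varnothing$.
\end{itemize}
Fix $\beta$ with
\begin{equation}\label{eq: beta}
\frac{1+r_n}{1+\alpha}<\beta<1+r_*,
\end{equation}
and in Case II also with $\beta<1$. Put $\kappa=1+r_*-\beta\in(0,1)$. Call $s$ \emph{obstructed} if there is $C$ such that for all large $t$ there is a proper subspace $W$ with
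\begin{equation}\label{eq: obstructed}
\Psi_{t\br,\,e^{-\beta t}}(s,W)\le C.
\end{equation}

\begin{lem}\label{lem: obstructed}
Almost every $s\in S$ for which the trajectory of $\varphi(s)$ is not dense is obstructed.
\end{lem}

\begin{proof}
For $O$ in a countable basis of nonempty open subsets of $X$, let $N_O$ be the set of $s\in\R^{n-1}$ whose trajectory avoids $O$. We show that every Lebesgue density point $s$ of $N_O$ lying in $S$ is obstructed. For $\|\zeta\|\le e^{-\beta t}$, put $\xi_j=e^{(1+r_j)t}\zeta_j$ and $R=g(s+\zeta)-g(s)-\nabla g(s)\cdot\zeta$. Then
\[
a_{t\br}h(\varphi(s+\zeta))=h(0,e^{(1+r_n)t}R)\cdot a_{t\br}z(-\nabla g(s))a_{t\br}^{-1}\cdot h(\xi)\,a_{t\br}A(s).
\]
As $t\to\infty$, the first factor tends to the identity uniformly in $\zeta$, by \eqref{eq: beta}. The second factor converges, by \eqref{eq: conj} and the definition of $S$. Hence there is a nonempty open set $O'$ such that, for large $t$, $h(\xi)a_{t\br}A(s)\Z^{n+1}\in O'$ implies $s+\zeta\notin N_O$.

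The vector $\xi$ ranges over a box $B$ with $T_j=e^{(1+r_j-\beta)t}\ge e^{\kappa t}$, and the left side of \eqref{eq: obstructed} equals $\|a_{t\br}A(s)w\|_B$. If $s$ were not obstructed, Proposition \ref{prop: boxes} would apply along a sequence $t_i\to\infty$. Then $s$ would not be a density point of $N_O$.
\end{proof}

It remains to prove:

\begin{prop}\label{prop: rational}
For almost every obstructed $s\in S$, the point $\varphi(s)$ lies on a rational hyperplane.
\end{prop}

We first note that an obstruction in $\mathcal S$ was very small a little earlier. Suppose that $W\in\mathcal S$ satisfies \eqref{eq: obstructed} at time $t=(1+\theta)\tau$, where $0<\theta\le\kappa/2$. Then
\begin{equation}\label{eq: backward}
\Psi_{\tau\br,\,e^{-\beta t}}(s,W)\ll Ce^{-r_*\theta\tau}.
\end{equation}
Indeed, going from time $t$ to time $\tau$ multiplies every coordinate involving $e_0$ by at most $e^{-r_*\theta\tau}$. This covers all the coordinates in the second term of $\Psi$. The remaining coordinates of $a_{t\br}A(s)w$ are at most $Ce^{-\kappa t}$, by \eqref{eq: key} and \eqref{eq: conj}, and they are multiplied by at most $e^{\theta\tau}$.

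Call a nonzero vector $v=(p,\bq)\in\Z^{n+1}$ \emph{$(\tau,\eta)$-tangent} at $s$ if
\[
|F_v(s)|\le e^{-\tau},\qquad\|\nabla F_v(s)\|\le e^{(\beta-1+2\eta)\tau},\qquad|q_n|\le e^{(r_n+2\eta)\tau}.
\]
Below, ``small $\eta$'' means small in terms of $\br,\alpha,\beta$, while ``large $\tau$'' may also depend on $s$ and $\eta$.

\begin{lem}\label{lem: tangent}
For almost every obstructed $s \in B_0$, all small $\eta$ and all large $\tau$ with $\Theta_{\tau\br}(s)\ge\tau$, there is a $(\tau,\eta)$-tangent vector.
\end{lem}

\begin{proof}
Let $W$ satisfy \eqref{eq: obstructed} at time $t=(1+\eta)\tau$. If $W$ is a line, its primitive vector is $(\tau,\eta)$-tangent by \eqref{eq: line}. Otherwise \eqref{eq: backward} and Corollary \ref{cor: ae}(i) give a line with $\Psi_{\tau\br,e^{-\beta t}}\le1$. Its primitive vector is $(\tau,\eta)$-tangent, by \eqref{eq: line} and $\beta<2$.
\end{proof}

\begin{lem}\label{lem: unique}
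Suppose that $r_n<(1+\alpha)r_*$. For almost every $s\in B_0$, all small $\eta$ and all large $\tau$:
\begin{enumerate}
\item $\Theta_{\tau\br}(s)\ge\tau$;
\item any two $v\in\Z^{n+1}$ with $\|a_{\tau\br}A(s)v\|\le e^{-\eta\tau}$ are proportional;
\item any two $(\tau,\eta)$-tangent vectors are proportional.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{lem: expansion} with $\bb=0$ gives $\Theta_\bt(s)\gg e^{t_*-(t_n-t_*)/\alpha}$. This is exponentially large in $t_0$ when $\bt/t_0$ is near $\br$. So (i) holds, and (ii) follows from Corollary \ref{cor: ae}(ii). For (iii), take
\[
t_n=(r_n+3\eta)\tau,\qquad t_j=\Big(r_j-\frac{4\eta}{n-1}\Big)\tau,\qquad\text{so that }t_0=(1-\eta)\tau.
\]
A $(\tau,\eta)$-tangent vector $v$ has $\|a_\bt A(s)v\|\le\max(e^{-\eta\tau},e^{(6\eta-\kappa)\tau})=e^{-\eta\tau}$. Now apply Corollary \ref{cor: ae}(ii) to this $\bt$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: rational} in Case I]
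Fix a small $\eta$. By Lemmas \ref{lem: tangent} and \ref{lem: unique}(i), for every large integer $\tau$ there is a $(\tau,\eta/2)$-tangent vector $v_\tau$. For large $\tau$, both $v_\tau$ and $v_{\tau+1}$ are $(\tau,\eta)$-tangent, so they are proportional. Hence all the $v_\tau$ with $\tau$ large are multiples of one primitive vector $v$. Then $|F_v(s)|\le e^{-\tau}$ for all large $\tau$, and $F_v(s)=0$.
\end{proof}

In Case II we will verify the condition on $\Theta$ only at specially chosen times. When $J$ contains every index $j$, we need one more lemma.

\begin{lem}\label{lem: convergents}
Suppose that $\alpha=1$ and $\nabla g=0$ on $S$. For almost every $s\in S$, every $\eta>0$ and all large $t$, the following holds. Let $p,q$ be coprime integers with $1\le q\le e^t$ and $|p+qg(s)|\le1/(10q)$, and let $\bk\in\Z^{n-1}\sm\{0\}$ satisfy $|k_j|\le e^{r_jt}$. Then
\[
\operatorname{dist}(q\,\bk\cdot s,\Z)\ge e^{-(1-r_n+\eta)t}.
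\]
\end{lem}

\begin{proof}
Since $\eta$ is arbitrary, it suffices to treat integers $t$. Let $Q\le e^t$ be a power of $2$, and consider $q\in[Q,2Q)$. Divide $\R^{n-1}$ into cubes of side $c/Q$. On the part of $S$ in one cube, $g$ varies by $O(c^2Q^{-2})$. For a small fixed $c$, two fractions $p/q$ arising from one cube therefore differ by less than $1/(4Q^2)$, and so they coincide. Thus the cube determines $q$.

For each $\bk\ne0$, the function $q\,\bk\cdot s$ varies by at least $c$ along some edge of the cube. So the inequality fails on a proportion $O(e^{-(1-r_n+\eta)t})$ of the cube. There are $O(e^{(1-r_n)t})$ vectors $\bk$ and $O(t)$ values of $Q$. The bad set at time $t$ thus has measure $O(te^{-\eta t})$, and the Borel--Cantelli lemma applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: rational} in Case II]
Let $\bb$ be obtained from $\br$ by replacing the entries indexed by $J$ with $0$. Put
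\[
\bar r=\sum_ib_i\in[r_n,1),\qquad m=n-\#J,\qquad Y=\{(p,\bq)\in\Z^{n+1}:q_j=0\text{ for }j\in J\}.
\]
For $s\in S$ and $j\in J$ we have $\partial_jF_v(s)=q_j$. So an integer vector $v$ lies in $Y$ as soon as $\|\nabla F_v(s)\|<1$ or $\|a_{\tau\bb}A(s)v\|<1$.

If $m\ge2$, fixing the variables $s_j$, $j\in J$, gives a $C^{1,1}$ hypersurface in $\R^m$. Among the weights $r_i/\bar r$, $i\notin J$, the last is the smallest. So Lemma \ref{lem: unique} applies to this slice, with $\beta=1$ and at time $\bar r\tau$. By Fubini's theorem, for almost every $s\in S$, all small $\eta$ and all large $\tau$:
\begin{itemize}
\item[(a)] any two $v\in\Z^{n+1}$ with $\|a_{\tau\bb}A(s)v\|\le e^{-\eta\tau}$ are proportional;
\item[(b)] any two $v\in Y$ with $|F_v(s)|\le e^{-\bar r\tau}$, $\|\nabla F_v(s)\|\le1$ and $|q_n|\le e^{(r_n+4\eta)\tau}$ are proportional.
\end{itemize}
Statement (a) also holds when $m=1$, because $a_{\tau\bb}A(s)Y$ is then a planar lattice of covolume $1$.

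Let $s\in S$ be obstructed and lie outside the null sets excluded so far. Suppose that $F_v(s)\ne0$ for all nonzero $v\in\Z^{n+1}$; we will reach a contradiction. Fix a small $\eta$ and put $\vre=\eta r_*/(2n)$. Call $\tau$ \emph{calm} if all nonzero vectors of $a_{\tau\bb}A(s)\Z^{n+1}$ have length at least $e^{-\vre\tau}$.

There are arbitrarily large calm times. Otherwise, by (a) with $\vre$ in place of $\eta$ and by continuity, a single primitive $v$ would satisfy $\|a_{\tau\bb}A(s)v\|<e^{-\vre\tau}$ for all large $\tau$. This would force $F_v(s)=0$.

Let $\tau$ be large and calm, and put $\bt=(1+\eta)\tau\br$. Then $\ell_\bt\ge e^{-r_n\tau}\ge e^{-\bar r\tau}$. Lemma \ref{lem: expansion}, with earlier time $\tau\bb$, gives $\Theta_\bt(s)\gg e^{\eta r_*\tau/2}$. By Lemma \ref{lem: tangent} there is a $((1+\eta)\tau,\eta)$-tangent vector. Since $\beta<1$, we conclude that for every large calm $\tau$ there is a primitive $v\in Y$ with
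\begin{equation}\label{eq: calm}
|F_v(s)|\le e^{-\tau},\qquad\|\nabla F_v(s)\|<1,\qquad|q_n|\le e^{(r_n+4\eta)\tau}.
\end{equation}
Fix such $\tau$ and $v$. We follow $v$ until it is about to grow past length $1$.

\emph{Suppose that $m\ge2$.} As $\bar r<1$ and $\eta$ is small, we have $(r_n+4\eta)(\bar r+\vre)\le r_n-\vre$, and in particular $\bar r+\vre<1$. Define $\tau'$ by $|F_v(s)|=e^{-(\bar r+\vre)\tau'}$, so that $\tau\le(\bar r+\vre)\tau'$. The $e_0$-coordinate of $a_{\tau'\bb}A(s)v$ has absolute value $e^{-\vre\tau'}$, and by \eqref{eq: calm} the others are no larger. By (a), again with $\vre$ in place of $\eta$, any shorter vector would come from an integer multiple of $v$. So $\tau'$ is calm.

Let $v'$ satisfy \eqref{eq: calm} at time $\tau'$. Then $|F_{v'}(s)|\le e^{-\tau'}<|F_v(s)|$, so $v'$ is not a multiple of $v$. But $v$ and $v'$ both satisfy the inequalities of (b) at time $\tau'$, a contradiction.

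\emph{Suppose that $m=1$.} Now $\nabla g=0$ on $S$, and we may write $v=(p,0,q)$ with $q\ge1$. Define $t\ge\tau$ by $|F_v(s)|=e^{-t}$. Then $q\le e^{(r_n+4\eta)t}$, so $p,q$ satisfy the conditions of Lemma \ref{lem: convergents}. For any integer vector $v'=(p',\bk,q')$ we have $\nabla F_{v'}(s)=\bk$ and
\begin{equation}\label{eq: eliminate}
qF_{v'}(s)-q'F_v(s)=q\,\bk\cdot s+(qp'-q'p).
\end{equation}
We claim that
\begin{equation}\label{eq: no short}
\|a_{t\br}A(s)v'\|\ge e^{-6\eta t}\quad\text{for all nonzero }v'\in\Z^{n+1}.
\end{equation}
If $v'$ violates this, then $|k_j|\le e^{r_jt}$, and \eqref{eq: eliminate} has absolute value at most $2e^{-(1-r_n+2\eta)t}$. Lemma \ref{lem: convergents} gives $\bk=0$, and then $qp'=q'p$. So $v'$ is a multiple of $v$, which is impossible because $e^t|F_v(s)|=1$.

Put $\theta=7n\eta/r_*$, and let $W$ satisfy \eqref{eq: obstructed} at time $t'=(1+\theta)t$. If $W\in\mathcal S$, then \eqref{eq: backward} gives $\|a_{t\br}A(s)w\|\ll Ce^{-7n\eta t}$. On the other hand, \eqref{eq: no short} and Minkowski's theorem give $\|a_{t\br}A(s)w\|\gg e^{-6n\eta t}$. So $W$ is a line, with primitive vector $v'=(p',\bk,q')$. By \eqref{eq: line},
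\[
\|\bk\|\le Ce^{(\beta-1)t'}<1,\qquad|F_{v'}(s)|\le Ce^{-t'},\qquad|q'|\le Ce^{r_nt'}.
\]
Hence $\bk=0$, and \eqref{eq: eliminate} gives $|qp'-q'p|\le Ce^{(r_n+4\eta-1)t}+Ce^{(r_n(1+\theta)-1)t}<1$. Thus $v'=\pm v$, contradicting $|F_{v'}(s)|<e^{-t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: dense}]
Combine Lemma \ref{lem: obstructed} with Proposition \ref{prop: rational}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm: hypersurface} and \ref{thm: hyperplane}]
We use Dani's correspondence \cite{Da,KW}. For $\sigma<1$ and $Q=e^t\geq 1$, a solution of \eqref{eq: dirichlet} gives a nonzero vector of $f_t^{(\br)}\bar u(\bv)$ of length at most $\sigma$. Conversely, a nonzero vector of length less than $\sigma$ gives a solution. The lattices with no nonzero vector of length at most $\sigma$ form a nonempty open set, which a dense trajectory visits at arbitrarily large times. So Theorem \ref{thm: hypersurface} follows from Theorem \ref{thm: dense}.

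An irrational hyperplane meets each rational hyperplane in a null set, which gives one direction of Theorem \ref{thm: hyperplane}. If $\bv$ lies on a rational hyperplane with integer coefficient vector $v$, then $a_{t\br}h(\bv)v\to0$. So the trajectory diverges and $\bv$ is singular, which gives the other direction.
\end{proof}

\section{Some examples}\label{sec: examples}

Here we prove Theorem \ref{thm: examples}.

\subsection{A $C^1$ example for Theorem \ref{thm: hypersurface}}
We adapt Khintchine's construction of singular vectors \cite{Kh}, in which one passes repeatedly from a rational hyperplane to a nearby one. The passage is made simultaneously for most points of a graph.

\begin{proof}[Proof of Theorem \ref{thm: examples}(i)]
Let $\Pi_1,\Pi_2,\dots$ be the rational hyperplanes. For $v=(p,\bq)$ write $v(\bx)=p+\bq\cdot\bx$. We construct smooth functions $g_k$ on $\R^{n-1}$ and decreasing sets $S_k$, each a finite disjoint union of closed balls. To each ball $B$ of $S_k$ we attach $v_B=(p,\bq)\in\Z^{n+1}$, with $q_n\ge1$, which vanishes on the graph of $g_k$ over $B$. Put $H_B=\|\bq\|$. We start with $g_0=0$, the unit ball, and the vector $e_n$. At each step we arrange the following.
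\begin{itemize}
\item $|S_{k+1}|\ge(1-4^{-k-1})|S_k|$, and $\|g_{k+1}-g_k\|_{C^1}$ is as small as we please.
\item If $B'\subset B$ is a ball of $S_{k+1}$, then $H_{B'}>H_B$, and each $\bx$ on the graph of $g_{k+1}$ over $B'$ satisfies
\begin{equation}\label{eq: step}
\bx\notin\Pi_{k+1},\qquad|v_B(\bx)|<2^{-k}H_{B'}^{-n}.
\end{equation}
\end{itemize}

Fix $B$, and write $v=v_B$ and $H=H_B$. Choose a smooth function $\chi$, supported in the open unit ball and equal to $1$ on a concentric ball of nearly full measure. Next choose a large integer $M$, and then a small $\eta>0$. Almost no $s\in B$ is badly approximable. So for almost every $s\in B$ there are integer affine functions $G(s)=k_0+\bk\cdot s$, with $Q=\|\bk\|$ arbitrarily large, such that $|G(s)|<\eta Q^{1-n}$. The point $s$ then lies in a ball of radius $R=\eta Q^{-n}$ centered at a zero $s_0$ of $G$. By Vitali's theorem, finitely many disjoint balls of this kind, contained in $B$, cover nearly all of $B$. On each of them set
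\[
g_{k+1}(s)=g_k(s)+\chi\Big(\frac{s-s_0}{R}\Big)\frac{G(s)}{MQq_n},
\]
and elsewhere leave $g_k$ unchanged. Since $|G|\le nQR$ on such a ball, the change has $C^1$ norm $O_\chi(1/M)$.

Where the cutoff equals $1$, the new graph lies in the zero set of $v'=MQv-(k_0,\bk,0)$. The corresponding height $H'$ lies between $(M-1)QH$ and $2MQH$. On this part of the graph,
\[
|v(\bx)|=\frac{|G(s)|}{MQ}\le\frac{n\eta}{MQ^n}\le n\eta M^{n-1}(2H)^n(H')^{-n}<2^{-k}(H')^{-n},
\]
if $\eta$ is small enough. The slope of the new hyperplane differs from the old one by a nonzero vector of length at most $1/M$. For large $M$ the new hyperplane is therefore not $\Pi_{k+1}$, and meets it in a closed null set. Let $S_{k+1}$ be a finite disjoint union of closed balls which avoid the projection of this null set and nearly fill the region where the cutoffs equal $1$. This completes the step.

The conditions \eqref{eq: step} are open, and they are imposed on compact sets. If the successive changes are small enough, then $g_k$ converges in $C^1$ to a function $g$ whose graph satisfies all of them. The set $\bigcap S_k$ has positive measure. Let $s$ belong to it, put $\bx=(s,g(s))$, and let $v_k,H_k$ be attached to the ball of $S_k$ containing $s$. Then $\bx$ is totally irrational. Given $\sigma>0$ and a large $t$, choose $k$ with $H_k\le\sigma e^{t/n}<H_{k+1}$. For equal weights $\br$,
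\[
\|a_{t\br}h(\bx)v_k\|\le\max(\sigma,2^{-k}\sigma^{-n})=\sigma.
\]
So the trajectory of $\bx$ diverges, and $\bx$ is singular.
\end{proof}

\subsection{A $C^{1,\alpha}$ example for Theorem \ref{thm: dense}}
Let $r'=\max_jr_j$, and choose $r_n$ so close to $1$ that
\begin{equation}\label{eq: gap}
(1+\alpha)(1+r')<1+r_n.
\end{equation}
The last coordinate is then expanded much faster than the others. We use it to steer the trajectory away from an open set, by nested intervals as in Schmidt's game \cite{Sc}.

\begin{proof}[Proof of Theorem \ref{thm: examples}(ii)]
Fix $\Lambda_0\in X$. Its stabilizer is discrete, so there is $c>0$ such that $a_{\tau'\br}h(0,y)a_{\tau\br}^{-1}$ does not fix $\Lambda_0$ when $\tau,\tau'\in[0,c]$ and $0<|y|\le c$. By compactness, for each $\vre>0$ there are $\delta>0$ and a neighborhood $O$ of $\Lambda_0$ such that, for every $\Lambda\in X$, the set
\begin{equation}\label{eq: bad set}
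\{y\in[0,c]:a_{\tau\br}h(\xi,y)\Lambda\in O\text{ for some }\tau\in[0,c],\ \|\xi\|\le\delta\}
\end{equation}
has diameter at most $\vre$. Choose a large $T$ such that $b=e^{(1+r')T}$ is an integer. Put $N=e^{(1+r_n)T}$ and $\vre=cN^{-2}$.

For $k\ge0$, call the cubes of the grid of side $\delta b^{-k-1}$ in $\R^{n-1}$ the cubes of \emph{level $k$}. To each such cube $Q$ we assign a closed interval $I_Q$ of length $cN^{-k-2}$, contained in the interval $I$ of the parent cube; for $k=0$ we take $I=[0,c/N]$. We require that $I_Q$ omit the $k$-th rational number, and that
\[
a_{t\br}h(s,y)\Z^{n+1}\notin O\qquad\text{for }s\in Q,\ y\in I_Q,\ t\in[kT,(k+1)T].
\]
To see that this is possible, cover the time interval by $\lceil T/c\rceil$ intervals $[t_1,t_1+c]$ with $t_1\in[kT,(k+1)T]$. Conjugation by $a_{t_1\br}$ stretches $Q\times I$ to a box with sides at most $\delta,\dots,\delta,c$. So by \eqref{eq: bad set}, each of these time intervals excludes a subset of $I$ of diameter at most $\vre N^{-k}=cN^{-k-2}$. Among $\lfloor N\rfloor$ nonoverlapping subintervals of $I$ of this length, at most $3\lceil T/c\rceil+2$ are lost. One remains if $T$ is large.

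Let $S$ be the set of $s\in[0,1]^{n-1}$ which, for every $k$, are at distance at least $\gamma(k+1)^{-2}b^{-k}$ from the boundaries of the cubes of level $k$. For small $\gamma>0$, this is a compact set of positive measure. For $s\in S$, let $g(s)$ be the common point of the intervals $I_Q$ with $s\in Q$. Then $g(s)$ is irrational, and the trajectory of $(s,g(s))$ avoids $O$.

If $s,s'\in S$ are first separated at level $k$, then $|g(s)-g(s')|\le cN^{-k-1}$, while $\|s-s'\|\gg(k+1)^{-2}b^{-k}$. By \eqref{eq: gap} we have $N>b^{1+\alpha}$, and hence $|g(s)-g(s')|\ll\|s-s'\|^{1+\alpha}$. By Whitney's extension theorem \cite[Chapter VI]{St}, $g$ extends to a $C^{1,\alpha}$ function with $\nabla g=0$ on $S$.

Finally, let $v=(p,\bk,q)$ be a nonzero integer vector. If $\bk=0$, then $F_v$ has no zero in $S$, since $g$ is irrational there. If $\bk\ne0$, then $\nabla F_v=\bk$ on $S$, so the zeros of $F_v$ in $S$ form a null set. Hence $(s,g(s))$ is totally irrational for almost every $s\in S$.
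\end{proof}

\end{document}
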